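\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{coro}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title[Nonsingular closed 1-forms and cross sections]{Convex sets of nonsingular closed 1-forms and cross sections of flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that on a closed manifold of dimension at least six, any compact convex set of cohomology classes of nonsingular closed 1-forms has representatives with a common gradient. The gradient can be taken transverse to a prescribed fibration with class in the set. This is a high-dimensional counterpart of Fried's theorem on fibered faces. Up to boundary cases it determines the rotation sets that occur in an isotopy class of diffeomorphisms. The proof combines a fibering theorem for several classes at once with a study of the Whitehead group of an intersection of Novikov rings.
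\end{abstract}
\maketitle

\section{Introduction}
Let $v$ be a smooth vector field on a closed connected smooth manifold $M$ of dimension $n$. We write $L(v)\subset H^1(M;\R)$ for the set of classes that contain a closed 1-form $\omega$ with $\omega(v)>0$ everywhere. Such a form has no zeros, and $v$ is its gradient for some Riemannian metric. The set $L(v)$ is an open convex cone, possibly empty, and its integral points are the classes of the cross sections to the flow, see Schwartzman \cite{schwar} and Fried \cite{fried2}. It lies in the open cone $N(M)$ of \emph{nonsingular} classes, those that contain a closed 1-form without zeros.

If $M$ is a hyperbolic 3-manifold, $N(M)$ is a finite disjoint union of convex cones by Thurston \cite{thurst}, and Fried \cite{fried1} showed that each of them is the cone of a single pseudo-Anosov flow. For $n\geq6$ the theorems of Farrell \cite{farrel} and Latour \cite{latour} decide whether a class lies in $N(M)$, but they treat one class at a time. Part of the dynamics is forced by the class. Sch\"utz \cite[Cor.8.4]{schzet} showed that the noncommutative zeta function, an algebraic count of closed orbits, is the same for all gradients of a nonsingular form and is computed by a torsion over the Novikov ring. However, a gradient can have many closed orbits that the zeta function does not see, and each of them confines $L(v)$ to a half space. So which convex cones in $N(M)$ belong to a flow? Our main theorem says that every open cone spanned by the interior of a compact convex subset does.

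\begin{theo}\label{main}
Let $M$ be a closed connected smooth manifold of dimension $n\geq6$ and let $C\subset N(M)$ be compact and convex.
\begin{enumerate}
\item There is a smooth vector field $v$ with $C\subset L(v)$.
\item If $C$ has interior points, there is a smooth vector field $v$ with $L(v)=\R_{>0}\cdot\Int C$.
\end{enumerate}
Let $\pi:M\to\R/\Z$ be any smooth fibration whose class lies in $\R_{>0}\cdot C$ in case (1), or in $\R_{>0}\cdot\Int C$ in case (2). Then $v$ can be chosen with $d\pi(v)=1$.
\end{theo}

No relation between the nonsingular representatives of different classes in $C$ is assumed. For example, if every class on a segment is nonsingular, then the endpoints have representatives all of whose convex combinations are nonsingular. The last sentence of the theorem makes it a statement about the isotopy class of the monodromy of $\pi$. It leads to the description of rotation sets in Corollary \ref{rot}.

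The proof has a geometric and an algebraic half. Let $G$ be the fundamental group and let $\Xi=(\xi_1,\ldots,\xi_m):G\to\Z^m$ be a homomorphism. The intersection of the Novikov rings of the $\xi_i$ is a ring, and it has a Whitehead group $\Wh(G;\Xi)$. For $m=1$ this is the group in which Latour's obstruction lies. Under a homotopy condition on the convex hull of the $\xi_i$, we show that a common gradient exists if and only if one torsion $\tau(M;\Xi)\in\Wh(G;\Xi)$ vanishes. That this torsion gives no new obstruction is a consequence of the following theorem.

\begin{theo}\label{alg}
For every group $G$ and every homomorphism $\Xi:G\to\Z^m$, the natural map $\Wh(G)\to\Wh(G;\Xi)$ is surjective and the natural map $\Wh(G;\Xi)\to\bigoplus_{i=1}^m\Wh(G;\xi_i)$ is injective.
\end{theo}

For $m=1$ the surjectivity follows from Pajitnov and Ranicki \cite{pajran}, and for a single real valued homomorphism it is due to Sch\"utz \cite{schwh}. Our proof applies the twisted Bass--Heller--Swan theorem of L\"uck and Steimle \cite{luecks} once for each class. It also uses the connection between Novikov acyclicity and finite domination, which for one class is due to Ranicki \cite{ranick}, and the Dennis trace in the manner of \cite[Lm.7.1]{schzet}.

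Novikov rings attached to cones were studied by Pajitnov \cite{pajcon}, who starts with a gradient and finds a cone over which its Novikov complex is defined. The cone of a given suspension flow in higher dimensions appears in Baik, Kim and Wu \cite{bakiwu}. Here the cone is given and the flow has to be found. An analogue of Fried's theorem for a class of free-by-cyclic groups was proved by Dowdall, Kapovich and Leininger \cite{dokale}. Our handle arguments follow the $s$-cobordism theorem \cite{kervai,milnhc}, and cancelling handles up to terms of small norm goes back to Latour \cite{latour} and Sch\"utz \cite{schcon}. These two papers work with the level sets of one closed form. Since we have several forms, we make all handle moves with an ordinary Morse function and produce the forms only at the end.

\section{Asymptotic cycles and contractions}\label{seccon}
Let $G=\pi_1(M)$ act on the universal cover $\tilde M$, and identify $H^1(M;\R)$ with $\mathrm{Hom}(G,\R)$. Fix a norm on $H_1(M;\R)$ and a smooth map $h:\tilde M\to H_1(M;\R)$ with $h(gx)=h(x)+[g]$. For a class $\xi$ we put $h_\xi=\xi\circ h$. Flows are lifted to covering spaces without change of notation.

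Let $\Phi$ be the flow of $v$. The \emph{asymptotic cycle} of an invariant probability measure $\mu$ is $\int_Mdh(v)\,d\mu\in H_1(M;\R)$. These cycles form a compact convex set $A(v)$. The next lemma goes back to Schwartzman \cite{schwar}.

\begin{lem}\label{schw}
The following are equivalent.
\begin{enumerate}
\item $\xi\in L(v)$.
\item $\xi$ is positive on $A(v)$.
\item There is $T>0$ with $h_\xi\circ\Phi_T>h_\xi$.
\end{enumerate}
\end{lem}
\begin{proof}
The value of $\xi$ on the cycle of $\mu$ is $\int\omega(v)\,d\mu$ for every representative $\omega$, so (1) implies (2). If (3) fails, there are arbitrarily long orbit segments along which the total change of $h_\xi$ is at most $0$. A weak limit of their time averages contradicts (2). If (3) holds, the differential of $\frac1T\int_0^Th_\xi\circ\Phi_t\,dt$ descends to a representative of $\xi$ that is positive on $v$.
\end{proof}

We take the notion of a contraction from Latour \cite{latour}.

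\begin{defi}
A \emph{contraction} for $\xi$ is a $G$-map $\varphi:\tilde M\to\tilde M$ that is $G$-homotopic to the identity and satisfies $h_\xi\circ\varphi\leq h_\xi-1$. We call $\xi$ \emph{tame} if both $\xi$ and $-\xi$ have contractions.
\end{defi}

The function $h\circ\varphi-h$ is $G$-invariant and hence bounded. Passing to iterates of $\varphi$, we see that the tame classes form an open cone. It does not contain $0$. It contains $N(M)$, since the flow of a gradient provides contractions.

Now fix classes $\xi_1,\ldots,\xi_m$ with convex hull $\Delta$. Write $h_i=h_{\xi_i}$ and
\[\tilde M_r=\{x\in\tilde M\mid h_i(x)\leq r\text{ for all }i\}.\]
Contractions in the separate directions of $\Delta$ can be combined. The idea of choosing the direction according to the position is that of Bieri and Renz \cite{bieren}.

\begin{prop}\label{contr}
Suppose every class in $\Delta$ has a contraction.
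\begin{enumerate}
\item There is $\lambda\geq0$ such that, for all $k$ and $r$, every map $(D^k,S^{k-1})\to(\tilde M,\tilde M_r)$ is homotopic relative to $S^{k-1}$ to a map into $\tilde M_{r+\lambda}$.
\item For every $K$ there is a $G$-map $\varphi:\tilde M\to\tilde M$, $G$-homotopic to the identity, with $h_i\circ\varphi\leq h_i-K$ for all $i$.
\end{enumerate}
\end{prop}
\begin{proof}
A homotopy $\varphi_s$, $0\leq s\leq1$, that starts at the identity extends to all $s\geq0$ by $\varphi_{s+1}=\varphi_s\circ\varphi_1$. By compactness we therefore find an open cover $U_1,\ldots,U_J$ of $\Delta$, such homotopies $\varphi^1,\ldots,\varphi^J$, and a constant $B$ with
\[h_\xi(\varphi^j_sx)\leq h_\xi(x)-s/2+B,\qquad |h(\varphi^j_sx)-h(x)|\leq B(s+1)\]
for all $\xi\in U_j$, $x\in\tilde M$ and $s\geq0$. Let $(\beta_j)$ be a partition of unity subordinate to the cover. For $\varepsilon>0$ define a function on $H_1(M;\R)$ by
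\[\rho(y)=\varepsilon^{-1}\log\sum_{i=1}^m\exp(\varepsilon\xi_i(y)).\]
It differs from $\max_i\xi_i$ by a bounded amount, its differential at every point lies in $\Delta$, and its Hessian is uniformly $O(\varepsilon)$. Put $\eta(x)=d\rho_{h(x)}$, $T=2(JB+2)$, $s_j(x)=T\beta_j(\eta(x))$ and
\[\Psi_s(x)=\varphi^J_{s\,s_J(x)}\circ\cdots\circ\varphi^1_{s\,s_1(x)}(x),\qquad0\leq s\leq1.\]
This homotopy need not be equivariant. We have $|h(\Psi_sx)-h(x)|\leq B(T+J)$, independently of $\varepsilon$. The value of $\eta(x)$ on $h(\Psi_1x)-h(x)$ is at most $-T/2+JB=-2$. For small $\varepsilon$ Taylor's formula gives $\rho\circ h\circ\Psi_1\leq\rho\circ h-1$. Extending $\Psi$ to all $s\geq0$ we get a constant $\lambda$ with
\[\max_ih_i(\Psi_sx)\leq\max_ih_i(x)-s+\lambda.\]
So $\Psi$ carries a disc as in (1) into $\tilde M_r$, while its boundary stays in $\tilde M_{r+\lambda}$. This proves (1).

For (2) we use induction over the skeleta of a triangulation of $M$. Choose one lift of each simplex, and choose $c$ with $|h_i|\leq c$ on all these lifts. Suppose the inclusion of the $(k-1)$-skeleton in $\tilde M$ is $G$-homotopic to a map that lowers every $h_i$ by at least $K$. Extend the homotopy equivariantly over the $k$-skeleton. The final map sends the boundary of each chosen $k$-simplex into $\tilde M_{c-K}$. By (1) we can deform it on this simplex, relative to the boundary, into $\tilde M_{c-K+\lambda}$. The equivariant extension lowers every $h_i$ by at least $K-2c-\lambda$. Since $K$ is arbitrary, this completes the induction.
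\end{proof}

\section{Whitehead groups of Novikov rings}\label{secalg}
In this section $G$ is any group and $\Xi=(\xi_1,\ldots,\xi_m):G\to\Z^m$ is a homomorphism. The Novikov ring $\widehat{\Z G}_\xi$ consists of the formal sums $\sum n_gg$ whose support has finite intersection with each set $\{\xi\geq r\}$. We put
\[\Lambda=\bigcap_{i=1}^m\widehat{\Z G}_{\xi_i},\qquad\|a\|=\max\{\exp\xi_i(g)\mid g\in\operatorname{supp}a,\ 1\leq i\leq m\},\]
with $\|0\|=0$. Then $\Lambda$ is a ring, complete for this submultiplicative non-archimedean norm, and $\Z G$ is dense in it. We call $g\in G$ \emph{negative} if $\xi_i(g)<0$ for all $i$. An element of $\Lambda$, or a matrix over $\Lambda$, is negative if only negative group elements occur in it. The elements $1+a$ with $a$ negative form a group of units, and we define
\[\Wh(G;\Xi)=K_1(\Lambda)\big/\big\langle[\pm g],\,[1+a]\ \big|\ g\in G,\ a\text{ negative}\big\rangle.\]
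For $m=1$ this is the quotient $\overline K{}^G_1(\widehat{\Z G}_\xi)/\overline W$ in the notation of \cite{schzet}.

A \emph{weighted module} is a finitely generated based free left $\Z G$ module with a weight $w(e)\in\Z^m$ for each basis element $e$. A homomorphism between weighted modules, or between their extensions to $\Lambda$, is a sum of terms $e\mapsto n\,g\,e'$. We give such a term the \emph{degree}
\[w(e)-w(e')-\Xi(g)\in\Z^m.\]
Degrees add under composition. A homomorphism is \emph{small} if the degrees of its terms are at least $1$ in every coordinate. When all weights are equal, this says that its matrix is negative.

\begin{lem}\label{small}\mbox{}
\begin{enumerate}
\item If $S$ is a small endomorphism over $\Lambda$, then $1+S$ is invertible, $(1+S)^{-1}-1$ is small, and $[1+S]=0$ in $\Wh(G;\Xi)$.
\item Let $B$ be a square matrix over $\Z G$ that is invertible over $\Lambda$ with $[B]=0$ in $\Wh(G;\Xi)$. After stabilizing $B$ we have $EDB=1+S$, where $E$ is a product of elementary matrices over $\Z G$, $D=\mathrm{diag}(\pm g,1,\ldots,1)$ and $S$ is negative.
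\end{enumerate}
\end{lem}
\begin{proof}
(1) The terms of $S^k$ have degree at least $k$ in every coordinate, so the geometric series converges. The diagonal entries of $S$ are negative. Gaussian elimination with pivot $1+S_{11}$ leaves a matrix of the same form with one row fewer, so $[1+S]$ is a sum of classes $[1+a]$ with $a$ negative.

(2) By definition there is such an equation in which $E$ is a product of elementary matrices over $\Lambda$. Approximate the factors by elementary matrices over $\Z G$. Being negative is an open condition.
\end{proof}

For $I\subset\{1,\ldots,m\}$ let $\cP_I$ be the additive category of weighted modules and those $\Z G$ homomorphisms whose terms have nonnegative $i$-th degree for all $i\in I$. Thus $\cP_\emptyset$ is equivalent to the category of finitely generated free $\Z G$ modules. We abbreviate $\cP=\cP_{\{1,\ldots,m\}}$. For $i\in I$ let $\ev_i:\cP_I\to\cP_I$ be the functor that deletes all terms of positive $i$-th degree. These functors are idempotent and commute. A morphism of $\cP$ is small exactly if every $\ev_i$ sends it to $0$. For $q=0,1$ put
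\[N_q(I)=\bigcap_{i\in I}\ker\big(\ev_i:K_q(\cP_I)\to K_q(\cP_I)\big).\]
Here and below $K_0$ means the Grothendieck group of the idempotent completion.

We use the following part of \cite[Th.0.1]{luecks}. Let $\cA$ be an additive category with an automorphism $\Theta$, and let $NK_q$ be the kernel of the map $K_q(\cA_\Theta[t])\to K_q(\cA)$ given by $t=0$. Then the map $NK_q\to K_q(\cA_\Theta[t,t^{-1}])$ induced by inclusion has a left inverse that is natural in $(\cA,\Theta)$. A morphism $X\to Y$ of $\cA_\Theta[t,t^{-1}]$ is a finite sum $\sum f_kt^k$ with $f_k:\Theta^kX\to Y$ in $\cA$, and in $\cA_\Theta[t]$ only $k\geq0$ is allowed.

\begin{prop}\label{nil}
The map $N_q(I)\to K_q(\Z G)$ is injective. Its image contains the intersection of the images of the groups $N_q(\{i\})$, $i\in I$.
\end{prop}
\begin{proof}
This is clear for $I=\emptyset$, and we pass from $I$ to $I\cup\{j\}$. Let $\cA\subset\cP_I$ consist of the morphisms of $j$-th degree $0$, and let $\Theta$ lower the $j$-th coordinate of every weight by $1$. Then
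\[\cP_I=\cA_\Theta[t,t^{-1}],\qquad\cP_{I\cup\{j\}}=\cA_\Theta[t].\]
So there is a map $r_j$ from $K_q(\cP_I)$ to the kernel of $\ev_j$ in $K_q(\cP_{I\cup\{j\}})$ that is left inverse to the map induced by inclusion. By naturality $r_j$ commutes with $\ev_i$ for $i\in I$, and with the passage from $I$ to $\emptyset$.

In particular $N_q(I\cup\{j\})\to N_q(I)$ is injective, which gives the first statement. Suppose $x\in K_q(\Z G)$ is the image of $y\in N_q(I)$ and of $z\in N_q(\{j\})$. Then $r_jy$ lies in $N_q(I\cup\{j\})$ and maps to $r_jx=z$ in $N_q(\{j\})$. Hence it maps to $x$.
\end{proof}

\begin{lem}\label{factor}
Let $\alpha$ be a morphism of $\cP$ such that every $\ev_i(\alpha)$ is an isomorphism. Then $\alpha=\beta(1+S)$ with $\beta$ an isomorphism of $\cP$ and $S$ small. If $\alpha$ is an automorphism whose class lies in $N_1(\{1,\ldots,m\})$, we can arrange that $[\beta]=0$ in $K_1(\cP)$.
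\end{lem}
\begin{proof}
Put $\alpha_0=\alpha$, $\beta_i=\ev_i(\alpha_{i-1})$ and $\alpha_i=\beta_i^{-1}\alpha_{i-1}$. By induction $\ev_l(\alpha_i)$ is an isomorphism for all $l$, and it is the identity for $l\leq i$. So $\alpha_m-1$ is small, and we take $\beta=\beta_1\cdots\beta_m$. Under the last hypothesis, induction also gives $[\beta_i]=0$ and $[\alpha_i]=[\alpha]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
We begin with surjectivity. By density and Lemma \ref{small}(1), every element of $\Wh(G;\Xi)$ is represented by a square matrix $B$ over $\Z G$ that is invertible over $\Lambda$. Regard $B$ as the differential $\partial:Y_1\to Y_0$ of a complex $Y$. Give the basis of $Y_0$ weight $0$ and the basis of $Y_1$ weight $(c,\ldots,c)$. For large $c$ this makes $Y$ a complex in $\cP$.

Let $s$ be a matrix over $\Z G$ so close to $B^{-1}$ that the chain map $\varphi=1-\partial s-s\partial$ is small. For large $k$ the map $\varphi^ks$ is a morphism of $\cP$. It is a chain homotopy between $e=\varphi^k$ and $e\varphi$. Hence $e\simeq e^2$ in $\cP$. The homotopy category of bounded complexes in an idempotent complete additive category is idempotent complete \cite[Th.2.8]{balsch}. So there are a bounded complex $Z$ in the idempotent completion of $\cP$ and chain maps
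\[\iota:Z\to Y,\qquad p:Y\to Z,\qquad\iota p\simeq e,\qquad p\iota\simeq1.\]
Over $\Z G$ we have $e\simeq1$, so there $\iota$ is a chain homotopy equivalence.

The identity of $Z$ is homotopic to $e'=pe\iota$, and $\ev_i(e')=0$. Thus every complex $\ev_i(Z)$ is contractible, and the Euler characteristic $\chi(Z)\in K_0(\cP)$ lies in $N_0(\{1,\ldots,m\})$. Its image in $K_0(\Z G)$ is $\chi(Y)=0$. By Proposition \ref{nil}, $\chi(Z)=0$. After adding elementary contractible complexes in the usual way we may therefore assume that $Z$ is a complex in $\cP$ itself.

Write $1-e'=\partial\gamma+\gamma\partial$ in $\cP$ and consider $\alpha=\partial+\gamma:Z_{\rm odd}\to Z_{\rm even}$. Since $\ev_i(\gamma)$ is a chain contraction of $\ev_i(Z)$, every $\ev_i(\alpha)$ is an isomorphism. Write $\alpha=\beta(1+S)$ as in Lemma \ref{factor}. Now $\gamma'=\gamma(1-e')^{-1}$ is a chain contraction of $\Lambda\otimes Z$, and $\gamma'-\gamma$ is small. So $\partial+\gamma'=\beta(1+S')$ with $S'$ small, and the torsion of $\Lambda\otimes Z$ in $\Wh(G;\Xi)$ is $[\beta]$. It follows that
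\[[B]=\tau(\Lambda\otimes Y)=[\beta]+\tau(\iota).\]
Both terms on the right come from $\Wh(G)$.

For injectivity we can now start with an invertible matrix $A$ over $\Z G$ whose class vanishes in every $\Wh(G;\xi_j)$. Lemma \ref{small}(2), applied to the single class $\xi_j$, gives $E_jD_jA=1+S_j$ with $\xi_j<0$ on the support of $S_j$. The inverse of $1+S_j$ over $\Z G$ equals the geometric series, so $\xi_j\leq0$ on its support. With all weights $0$, the matrix $1+S_j$ is thus an automorphism in $\cP_{\{j\}}$ that $\ev_j$ sends to $1$. Hence $[A]+[D_j]$ lies in the image of $N_1(\{j\})$.

We claim that $[D_j]\in K_1(\Z G)$ does not depend on $j$. Define
\[\delta:K_1(\Z G)\to\{\pm1\}\times G_{ab}\]
as follows. The first component is induced by the augmentation. The second is the component at the trivial conjugacy class of the Dennis trace $[X]\mapsto[\operatorname{trace}X^{-1}\otimes X]\in HH_1(\Z G)$. Then $\delta[\pm g]=(\pm1,[g])$, see the proof of \cite[Lm.7.1]{schzet}. Under $g\mapsto t^{-\xi_j(g)}$ the determinant of $1+S_j$ becomes a unit of $\Z[t]$ with constant term $1$, so it is $1$. The only terms $g_1\otimes g_2$ with $g_1g_2=1$ in the Dennis trace of $1+S_j$ are multiples of $1\otimes1$, which is a boundary. So $\delta[1+S_j]$ is trivial, and $\delta[D_j]$ is the inverse of $\delta[A]$. Since $[\pm g]$ is determined by $\delta[\pm g]$, the claim follows.

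By Proposition \ref{nil}, $[A]+[D_1]$ comes from $N_1(\{1,\ldots,m\})$. By Lemma \ref{factor} it equals $[1+S]$ for some small $S$. So $[A]=0$ in $\Wh(G;\Xi)$ by Lemma \ref{small}(1).
\end{proof}

Return to $G=\pi_1(M)$, and suppose that all classes in the convex hull of the integral classes $\xi_1,\ldots,\xi_m$ are tame. Let $C_\ast(\tilde M)$ be the simplicial $\Z G$ complex of a smooth triangulation. Take a simplicial approximation to the map in Proposition \ref{contr}(2). This changes the values of $h$ by an amount bounded independently of $K$. For large $K$ we obtain a negative chain map $\varphi\simeq1$ of $C_\ast(\tilde M)$. Over $\Lambda$ the map $1-\varphi$ is invertible and null-homotopic. So $\Lambda\otimes_{\Z G}C_\ast(\tilde M)$ is contractible, and we denote its torsion by
\[\tau(M;\Xi)\in\Wh(G;\Xi).\]

\section{Cancelling handles up to negative terms}\label{secblock}
We keep the integral classes $\Xi=(\xi_1,\ldots,\xi_m)$ and continue to assume that their convex hull consists of tame classes. Handles are always attached in nondecreasing order of index. If we push a $k$-dimensional polyhedron in $\tilde M$ off the handles of index greater than $k$, one handle of $M$ after another, then $h$ changes by at most a constant that depends only on the decomposition.

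\begin{defi}
A \emph{block of index $k$} is a compact cobordism $(W;\partial_-W,\partial_+W)$ of codimension $0$ in $M$, built on $\partial_-W$ from $k$-handles $q_1,\ldots,q_r$ and $(k+1)$-handles $p_1,\ldots,p_r$, together with lifts $\tilde q_j,\tilde p_j$ to $\tilde M$ such that the following holds. The attaching sphere of $\tilde p_j$ is transverse to the belt spheres of all $g\tilde q_l$. It meets the belt sphere of $\tilde q_j$ in exactly one point. All its other intersection points lie on belt spheres of handles $g\tilde q_l$ with $g$ negative.
\end{defi}

With suitable orientations the boundary matrix of a block is $1+S$ with $S$ negative. So its relative chain complex is acyclic over $\Lambda$, with torsion $0$ in $\Wh(G;\Xi)$. A block turned upside down is a block of index $n-k-1$ for $-\Xi$.

We call a vector field $u$ on a cobordism $W\subset M$ \emph{descending} if it points inward along $\partial_+W$ and outward along $\partial_-W$, and there are $a,b>0$ such that every lifted orbit segment $x:[0,T]\to\tilde M$ satisfies
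\begin{equation}\label{desc}
h_i(x(T))-h_i(x(0))\leq b-aT\qquad\text{for all }i.
\end{equation}
Descending fields on finitely many consecutive cobordisms fit together after isotopies in boundary collars. The result is descending, since an orbit passes through each cobordism at most once.

\begin{lem}\label{flow}
Every block carries a descending vector field.
\end{lem}
\begin{proof}
Realize the handles by a Morse function with the critical points $q_j$ on one level and the $p_j$ on a higher level. Let $u_0$ be the negative of a corresponding gradient-like field. Let $\tilde K_j$ be the closure of the unique trajectory from $\tilde p_j$ to $\tilde q_j$. The images $K_j\subset W$ are disjoint arcs.

We use Assertions 2 and 6 in the proof of \cite[Th.5.4]{milnhc}. They are local near one transverse trajectory and give the following. After a preliminary change of $u_0$ that creates no new trajectories between critical points, the $K_j$ have disjoint compact ball neighborhoods $U_j$ with this property: for any compact neighborhood $U_j'\subset\Int U_j$ of $K_j$, we can alter $u_0$ inside $U_j'$ so that no forward half-orbit stays in $U_j$. Let $\tilde U_j'\subset\tilde U_j$ be the lifts containing $\tilde K_j$.

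We claim that if the $U_j'$ are small enough, then $g$ is negative whenever there is a segment of a $u_0$-trajectory from $\tilde U_j'$ to $g\tilde U_l'$ that is not contained in $\tilde U_j$. Otherwise let the $U_j'$ shrink to the $K_j$. A subsequence of the offending segments has constant $j,l,g$ and converges to a broken segment from $\tilde K_j$ to $g\tilde K_l$ that is not contained in $\tilde K_j$. The arcs are unions of complete trajectories, so the broken segment can leave or enter one of them only at a critical point. Every nonconstant trajectory between critical points runs from index $k+1$ to index $k$. Hence the limit is a trajectory from $\tilde p_j$ to $g\tilde q_l$ other than the one in $\tilde K_j$. Then $g$ is negative, a contradiction.

Fix such $U_j'$ and let $u$ be the altered field. A \emph{visit} of an orbit segment of $u$ is a maximal time interval spent in some $U_j$ during which the orbit meets $U_j'$. By compactness, visits have bounded duration. Outside its visits the orbit follows $u_0$ and the Morse function decreases at a definite rate, so the complementary intervals have bounded duration too. The number of visits thus grows at least linearly with $T$. If consecutive visits of a lifted orbit take place in $g\tilde U_j$ and $g'\tilde U_l$, the claim shows that $g^{-1}g'$ is negative. So $\xi_i(g')\leq\xi_i(g)-1$ for all $i$, and (\ref{desc}) follows.
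\end{proof}

To construct blocks we need the Whitney trick. For $k=2$ we cannot expect Whitney discs to miss all belt spheres, but it is enough that they meet only negative ones.

\begin{lem}\label{whit}
Let $n\geq6$ and $2\leq k\leq n-4$. Suppose a handle decomposition of $M$ begins with blocks $W_0,\ldots,W_{k-1}$ of indices $0,\ldots,k-1$. Let $q_1,\ldots,q_r$ be all the remaining $k$-handles. Let $p_1,\ldots,p_r$ be $(k+1)$-handles whose incidence matrix with the $q_l$ is $1+S$, with $S$ negative. Then after an isotopy of the attaching spheres the $q_l$ and $p_j$ form a block.
\end{lem}
\begin{proof}
Let $V$ be the boundary of the union of all handles of index at most $k$. Then $\pi_1(V)=G$. Let $A_j\subset V$ be the attaching sphere of $p_j$ and $B_l\subset V$ the belt sphere of $q_l$. Let $V^\circ$ be the complement in $\tilde V$ of all $g\tilde B_l$ with $g$ not negative.

We claim that $V^\circ$ is simply connected. For $k\geq3$ this is general position. Let $k=2$, let $Y_0\subset\tilde M$ be the preimage of $W_0\cup W_1$, and let $Y$ be the union of $Y_0$ with the handles $g\tilde q_l$ for negative $g$. Up to homotopy, $V^\circ$ is $\partial Y$ with a locally finite family of circles removed. Since $Y$ has only handles of index at most $2$ and $n\geq6$, we get $\pi_1(V^\circ)=\pi_1(Y)$.

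A loop in $Y$ is homotopic to a loop in $Y_0$. By Lemma \ref{flow} there is a descending field on $W_0\cup W_1$, and its flow is defined for all positive times. It carries the loop, within $Y_0$, into $\tilde M_{-R}$ for any given $R$. By Proposition \ref{contr}(1) the loop then bounds a disc in $\tilde M_{-R+\lambda}$. Push this disc off the handles of index at least $3$. For large $R$ it meets $g\tilde q_l$ only for negative $g$, so it lies in $Y$. This proves the claim.

Suppose $g$ is not negative and $\tilde A_j$ meets $g\tilde B_l$ in two points of opposite sign. Join them by arcs in both spheres that avoid the lifts of all other intersection points. By the claim, the resulting circle bounds a disc that is standard near its boundary and whose interior lies in $V^\circ$. Project the disc to $V$ and put it in general position. As $\dim V\geq5$ and $k+2<\dim V$, it is embedded and its interior misses the attaching spheres. The interior meets belt spheres in finitely many points, and in the lifted disc these lie on spheres $g'\tilde B_{l'}$ with $g'$ negative.

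The framing for the Whitney move exists because the signs are opposite and $\dim B_l\geq3$, see the proof of \cite[Th.6.6]{milnhc}. Move $A_j$ across a thin neighborhood of the disc. The two points disappear. New intersection points of $\tilde A_j$ arise only near the interior intersections, so they lie on negative translates. After finitely many such moves, for all $g$ that are not negative, the number of points in $\tilde A_j\cap g\tilde B_l$ is the absolute value of the coefficient of $g$ in $(1+S)_{jl}$. This is the block condition.
\end{proof}

\section{Proof of the main theorem, Part 1}\label{secone}
A closed connected hypersurface $\Sigma\subset M$ \emph{divides} $v$ if it is transverse to $v$, it separates $M$, and the pair $(M,\Sigma)$ is 2-connected. An orbit meets such a hypersurface at most once. The next theorem is a fibering theorem for several classes. For $m=1$ the equivalence of (1) and (3) is the theorem of Farrell and Latour for an integral class.

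\begin{theo}\label{fib}
Let $n\geq6$ and let $\xi_1,\ldots,\xi_m$ be integral classes with convex hull $\Delta$. The following are equivalent.
\begin{enumerate}
\item There is a vector field $v$ with $\xi_1,\ldots,\xi_m\in L(v)$.
\item All classes in $\Delta$ are tame, and $\xi_1,\ldots,\xi_m$ are nonsingular.
\item All classes in $\Delta$ are tame, and $\tau(M;\Xi)=0$.
\end{enumerate}
If they hold, $v$ can be chosen to have a dividing hypersurface.
\end{theo}
\begin{proof}
Since $L(v)$ is convex, (1) implies (2). If $\xi_i$ is nonsingular, then $\tau(M;\xi_i)=0$ by Latour \cite{latour}; this is also the case of \cite[Th.1.1]{schzet} in which the Novikov complex is zero. As $\tau(M;\xi_i)$ is the image of $\tau(M;\Xi)$, Theorem \ref{alg} shows that (2) implies (3).

Assume (3). We will write $M=W_0\cup\ldots\cup W_{n-1}$ as a union of consecutive blocks, where $W_k$ has index $k$. Start with a handle decomposition that has one 0-handle and one $n$-handle.

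\emph{The blocks $W_0$ and $W_1$.} Since $0\notin\Delta$, there is a negative element $t\in G$. Insert a cancelling pair of indices $1$ and $2$, and slide the new 1-handle until it represents $t$. Together with the 0-handle it forms a block $W_0$.

Let $x_1,\ldots,x_r\in G$ be represented by the other 1-handles. The preimage in $\tilde M$ of the handles of index at most $1$ is a thickened Cayley graph for the generators $t,x_1,\ldots,x_r$. Lift the $j$-th handle to the edge from $1$ to $x_j$. For large $N$, Proposition \ref{contr}(1) gives an edge path from $x_jt^N$ to $t^N$ all of whose vertices are negative. Form the loop that runs from $1$ to $x_j$ along the chosen edge, then along $t$-edges to $x_jt^N$, then along this path, and back to $1$ along $t$-edges. It uses the chosen $x_j$-edge once. Its other edges are $t$-edges or negative translates of the chosen edges.

Realize these $r$ loops by disjoint circles in the boundary of the 1-handlebody that cross the belt spheres as prescribed and miss the 2-handles. The level above the 2-handles has dimension at least $5$ and fundamental group $G$. The circles are null-homotopic there, so they are isotopic to trivial circles. We can therefore insert cancelling pairs of indices $2$ and $3$ whose 2-handles are attached along them, as in \cite[Th.8.1]{milnhc}. The new 2-handles and the $r$ remaining 1-handles form a block $W_1$.

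The same construction for $-\Xi$, with the decomposition turned upside down, gives $W_{n-1}$ and $W_{n-2}$.

\emph{The blocks $W_k$ for $2\leq k\leq n-4$.} Suppose $W_0,\ldots,W_{k-1}$ have been constructed and the cobordism $Z$ between $W_{k-1}$ and $W_{n-2}$ has handles of indices $k,\ldots,n-2$ only. Let $D_\ast$ be its relative handle chain complex over $\Z G$. The handle complex of $M$ is simple homotopy equivalent to $C_\ast(\tilde M)$, and it has a filtration whose quotients are $D_\ast$ and the complexes of the blocks. So $\Lambda\otimes D_\ast$ is acyclic with torsion $\tau(M;\Xi)=0$.

In particular $\Lambda\otimes D_{k+1}\to\Lambda\otimes D_k$ is onto. By density, for every $k$-handle $q_j$ of $Z$ there is $c_j\in D_{k+1}$ such that $\partial c_j-\tilde q_j$ has negative coefficients. For each $j$ insert a cancelling pair of indices $k+1$ and $k+2$ in $Z$. Slide the new $(k+1)$-handle $p_j$ over the old ones until $\partial\tilde p_j=\partial c_j$. By Lemma \ref{whit} we can arrange that the $q_j$ and $p_j$ form a block $W_k$. The rest of $Z$ has handles of indices $k+1,\ldots,n-2$.

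\emph{The block $W_{n-3}$.} What remains has handles of indices $n-3$ and $n-2$. As before, its boundary matrix is invertible over $\Lambda$ and has class $0$ in $\Wh(G;\Xi)$. Turn $M$ upside down and replace $\Xi$ by $-\Xi$. The remaining handles now have indices $2$ and $3$ and lie on top of blocks of indices $0$ and $1$. Up to sign, their boundary matrix is the conjugate transpose of the previous one for the involution $g\mapsto\pm g^{-1}$ given by the orientation character. So it has class $0$ in $\Wh(G;-\Xi)$.

The operations in Lemma \ref{small}(2) are realized by inserting cancelling pairs, changing the lift and orientation of a 3-handle, and sliding 3-handles. They bring the matrix into the form $1+S$ with $S$ negative for $-\Xi$. Lemma \ref{whit} with $k=2$ gives the last block.

By Lemma \ref{flow}, $M$ carries a descending field $u$. By (\ref{desc}) and Lemma \ref{schw}, all $\xi_i$ lie in $L(v)$ for $v=-u$. The hypersurface $\Sigma=W_2\cap W_3$ is transverse to $v$ and separates $M$. Its upper side is built on it from handles of index at least $3$, and its lower side from handles of index at least $n-3\geq3$. So $\Sigma$ divides $v$.
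\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Since $N(M)$ is open, $C$ lies in a convex polytope in $N(M)$ with rational vertices. Multiply the vertices by a common positive integer and apply Theorem \ref{fib}. Note that the field obtained has a dividing hypersurface.
\end{proof}

Condition (2) of Theorem \ref{fib} asks only for the vertices to be nonsingular. This gives information about $N(M)$ itself.

\begin{coro}
If $n\geq6$ and $C$ is a convex set of tame classes, then $C\cap N(M)$ is convex.
\end{coro}
\begin{proof}
Surround two points of $C\cap N(M)$ by small rational simplices. Their vertices are nonsingular, and the convex hull of all the vertices consists of tame classes. After scaling, Theorem \ref{fib} shows that this hull lies in some $L(v)$.
\end{proof}

\section{Proof of the main theorem, Part 2}\label{sectwo}
To obtain a cone exactly we add asymptotic cycles to a flow that has too few. We do this with a plug of the kind introduced by Wilson \cite{wilson}, placed along a dividing hypersurface. That symbolic systems can have arbitrary convex rotation sets is known from Kucherenko and Wolf \cite{kucwol}; we give the simple version that we need.

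\begin{proof}[Proof of Theorem \ref{main}(2)]
Let
\[K=\{y\in H_1(M;\R)\mid\xi(y)\geq0\text{ for all }\xi\in C\}.\]
By convex duality, $\R_{>0}\cdot\Int C$ is the set of classes that are positive on $K-\{0\}$. By Lemma \ref{schw} it suffices to find a field whose asymptotic cycles lie in $K-\{0\}$ and meet every ray of $K$. Let $v$ be the field of Section \ref{secone}, with $C\subset L(v)$ and a dividing hypersurface $\Sigma$. Then $A(v)\subset K-\{0\}$.

Fix $\xi_0\in\Int C$. As $K\cap\{\xi_0=1\}$ is compact, there are integral classes $y_1,\ldots,y_r$ with $\xi_0(y_j)>0$ whose nonnegative combinations include $K$. They are represented by loops in $\Sigma$. We build a suspended horseshoe along these loops. Take a flow box in $\Sigma$, with $r$ disjoint horizontal slabs in its exit face and $r$ disjoint vertical slabs in its entrance face. Join the $j$-th horizontal slab to the $j$-th vertical slab by a flow tube that follows the $j$-th loop and induces an affine horseshoe map, composed with a reflection if the orientations require it. The tubes can be chosen disjoint since $\dim\Sigma\geq5$. Extend to a vector field $w$ on $\Sigma$. The orbits that stay in the box and the tubes form a suspension of the full shift on $r$ symbols. Along a segment of such an orbit the change of $h$ is, up to a bounded error, the sum of the $y_j$ over the symbols read.

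Let $\Omega$ be the set of bi-infinite sequences in which, for every finite subword, this sum lies within distance $R=\sum|y_j|$ of $K$. It is closed and shift invariant. Let $X\subset\Sigma$ be the corresponding compact invariant set of $w$. The asymptotic cycle of an invariant probability measure on $X$ lies in $K$. It is not zero, because $\xi_0$ is positive on it.

Now let $y=\sum c_jy_j\in K-\{0\}$ with $c_j\geq0$. For each $j$ with $c_j>0$, place the symbol $j$ at the points of $c_j^{-1}\Z\subset\R$. Read off the symbols from left to right, breaking ties arbitrarily. A subword that spans an interval of length $T$ contains the symbol $j$ between $c_jT-1$ and $c_jT+1$ times. Its sum is therefore within $R$ of $Ty$. So the sequence lies in $\Omega$, and a limit of time averages along its orbit has a positive multiple of $y$ as asymptotic cycle.

Choose a collar $\Sigma\times[-1,1]$ with coordinates $(x,z)$ in which $v$ is a positive constant multiple of $\partial_z$. After rescaling we may assume $v=\partial_z$ there. On the collar replace $v$ by
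\[v'=\chi(z)\,w+\kappa(x,z)\,\partial_z.\]
Here $\chi(0)=1$, the smooth function $\kappa\geq0$ vanishes exactly on $X\times\{0\}$, and $\chi=0$, $\kappa=1$ near $z=\pm1$. Since $\Sigma$ separates, there is a smooth function on $M$ that is locally constant outside the collar and, inside it, is a function of $z$ with positive derivative on $(-1,1)$. Its derivative along $v'$ is nonnegative and has integral $0$ for every invariant measure. So an invariant measure of $v'$ is the sum of an invariant measure of $v$ and an invariant measure on $X\times\{0\}$. Hence $A(v')$ lies in $K-\{0\}$ and meets every ray of $K$. Note that $\Sigma\times\{1\}$ divides $v'$.
\end{proof}

\section{Proof of the main theorem, Part 3}\label{secthree}
It remains to make the flow transverse to a given fibration. Two fibrations in the same class differ by an $h$-cobordism of the fiber and a pseudo-isotopy. We will place both in a region through which no orbit recurs. In this section $I=[0,1]$.

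\begin{lem}\label{supp}
Let $W$ be an $h$-cobordism of dimension at least $6$ between closed connected manifolds $F_0$ and $F_1$. Let $D\subset F_0$ be a compact submanifold of codimension $0$ with $(F_0,D)$ 2-connected, and let $D\times I\subset W$ be a product region running from $F_0$ to $F_1$. Then every diffeomorphism of $W$ that is the identity on $F_0$ is isotopic, relative to $F_0$, to one supported in $D\times I$.
\end{lem}
\begin{proof}
Let $W'$ be an inverse of $W$, so that $W\cup W'\cong F_0\times I$ and $W'\cup W\cong F_1\times I$, see \cite[\S11]{milnwt}. Write $W\cong W\cup W'\cup W$. After an isotopy the diffeomorphism is the identity on the first two pieces, which form a collar of $F_0$. It is then supported in the last two pieces, which form a collar of $F_1$. So it is a pseudo-isotopy of $F_1$. By uniqueness of collars we may take this collar to be compatible with $D\times I$.

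The pair $(F_1,\Int D\times\{1\})$ is 2-connected and $\dim F_1\geq5$. By Stallings' engulfing theorem \cite{stalli}, the 2-skeleton of a triangulation of $F_1$ can be moved into $\Int D\times\{1\}$. The complement of $\Int D\times\{1\}$ then lies in the interior of a smooth regular neighborhood $B$ of the moved dual skeleton, compare \cite{hirsch}. Thus $B$ has handles of index at most $\dim F_1-3$. By Hudson's theorem \cite[Th.2.1, Add.2.1.2]{hudson}, see also \cite{bularo}, the space of concordance embeddings $B\times I\to F_1\times I$ is connected for such $B$. By isotopy extension our pseudo-isotopy is isotopic to one that is the identity on $B\times I$.
\end{proof}

The fields constructed in Sections \ref{secone} and \ref{sectwo} have dividing hypersurfaces. So the next proposition completes the proof of Theorem \ref{main}.

\begin{prop}
Let $n\geq6$, let $v$ have a dividing hypersurface $\Sigma$, and let $\pi:M\to\R/\Z$ be a fibration whose class lies in $L(v)$. Then there is a vector field $v'$ with $d\pi(v')=1$ and $L(v')=L(v)$.
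\end{prop}
\begin{proof}
We may assume that the class of $\pi$ is primitive. Choose a fibration $\pi_0$ in this class with $d\pi_0(v)>0$, and rescale $v$ so that $d\pi_0(v)=1$. Choose $v_1$ with $d\pi(v_1)=1$. Let $\bar M$ be the infinite cyclic cover and $t$ the covering transformation that raises the lifts of $\pi_0$ and $\pi$ by $1$. In $\bar M$ take a fiber $F_0$ of $\pi_0$ and, far above it, a fiber $F_1$ of $\pi$. Let $f_0$ and $f_1$ be the return maps of $v$ and $v_1$ on them. The region $W$ between $F_0$ and $F_1$ is an $h$-cobordism.

Choose a compactly supported field on $\bar M$ that equals $v$ between $F_0$ and $tF_0$, and equals $v_1$ between $F_1$ and $tF_1$. Its time one map followed by $t^{-1}$ is a diffeomorphism $\gamma$ of $W$ that restricts to $f_0$ and $f_1$. Its flow defines a map from the mapping torus $T(\gamma)$ to $M$, which restricts to the given identifications $T(f_0)=M=T(f_1)$. Put $H=\pi_1(F_0)$ and let $\tau\in\Wh(H)$ be the torsion of $W$. The existence of $\gamma$ shows that $f_{0\ast}\tau=\tau$.

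Let $O\subset F_0$ be the open set of points whose $v$-orbit in $M$ meets $\Sigma$. In $\bar M=F_0\times\R$, the orbits through the preimage $\bar\Sigma$ of $\Sigma$ form the set $O\times\R\cong\bar\Sigma\times\R$. Therefore $(F_0,O)$ is 2-connected. Following orbits gives a covering $O\to\Sigma$ whose group is infinite cyclic, generated by $f_0$.

Deform three copies of the inclusion of the 2-skeleton of $F_0$ into $O$. Since $\dim\Sigma\geq5$, we may assume that their projections to $\Sigma$ are disjoint embeddings. Let $D,D',D''\subset O$ be regular neighborhoods so thin that their union still embeds in $\Sigma$. Their inclusions in $F_0$ are 2-connected. Join $D$ to $D'$ by a 1-handle in $O$, and add finitely many 2-handles in $O$ that kill the kernel of $H\ast H\to H$. This gives a connected submanifold $E_1\supset D\cup D'$ with $\pi_1(E_1)=H$. In the same way construct $E_2\supset D'\cup f_0D$. By general position, the new handles can be chosen to project injectively to $\Sigma$, and so that apart from their attaching regions the projections miss each other and the images of $D,D',D''$. Put $E=E_1\cup E_2\cup D''$. Then $E_1\cap E_2=D'$, the set $D''$ misses $E_1\cup E_2$, and
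\begin{equation}\label{wander}
x\in E,\quad f_0^kx\in E,\quad k\geq1\qquad\Longrightarrow\qquad k=1\text{ and }x\in D.
\end{equation}

We use the classification of $h$-cobordisms by their torsion \cite{kervai,milnwt}, relative to the boundary. Choose an $h$-cobordism on $D$ with torsion $\tau$ and one on $D'$ with torsion $-\tau$, both trivial near the boundary of the base. Transport the first to $f_0D$ by $f_0$; its torsion is $f_{0\ast}\tau=\tau$. Write $W[\,\cdots]$ for $F_0\times I$ with these $h$-cobordisms inserted over the listed sets. We may identify $W$ with $W[D]$ relative to $F_0$. There are diffeomorphisms
\[W[D]\stackrel{\hat f}{\longrightarrow}W[f_0D]\stackrel{\chi_1}{\longrightarrow}W[D,D',f_0D]\stackrel{\chi_2}{\longrightarrow}W[D].\]
Here $\hat f$ is the evident extension of $f_0\times\mathrm{id}$. The map $\chi_1$ exists because the torsions over $D$ and $D'$ cancel within $E_1$. The map $\chi_2$ exists because those over $D'$ and $f_0D$ cancel within $E_2$. Each $\chi_i$ is the identity on $F_0$ and over the complement of $E_i$.

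The composition agrees with $\gamma$ on $F_0$. By Lemma \ref{supp}, $\gamma$ is isotopic relative to $F_0$ to
\[\gamma'=\chi_3\chi_2\chi_1\hat f,\]
where $\chi_3$ is supported in $D''\times I$. Let $f$ be the restriction of $\gamma'$ to $F_1$.

Outside $D$ the product structure identifies $F_1$ with $F_0$. Let $\hat E$ be the part of $F_1$ over $E$. For $x\notin D$ we have $f(x)=f_0(x)$ if $f_0(x)\notin E$, and $f(x)\in\hat E$ otherwise. By (\ref{wander}), a point of $E-D$ never returns to $\hat E$ under $f$. The part of $F_1$ over $D$ is mapped by $f$ into $E_2\subset E-D$. So every orbit of $f$ meets $\hat E$ at most twice. Likewise every orbit of $f_0$ meets $E$ at most twice.

By Poincar\'e recurrence, the invariant probability measures of both maps are carried by the set $Y$ of points whose entire $f_0$-orbit misses $E$. On $Y\times I$ we have $\gamma'=f_0\times\mathrm{id}$. Hence the suspension flows of $f_0$ and $f$ have the same asymptotic cycles in $H_1(T(\gamma');\R)$.

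The isotopy from $\gamma$ to $\gamma'$ gives a diffeomorphism $T(\gamma)\cong T(\gamma')$. It is the identity on $T(f_0)$ and restricts to a diffeomorphism $T(f_1)\cong T(f)$ over the circle. Let $v'$ be the field on $M=T(f_1)$ that corresponds to the suspension flow of $f$. Then $d\pi(v')=1$, and the map $T(\gamma)\to M$ shows that $A(v')=A(v)$. By Lemma \ref{schw}, $L(v')=L(v)$.
\end{proof}

\section{Cones vs.\ rotation sets}
Let $f$ be a diffeomorphism of a closed connected manifold $F$, let $\pi:M\to\R/\Z$ be its mapping torus, and let $\xi$ be the class of $\pi$. The return maps of the vector fields with $d\pi(v)=1$ are exactly the diffeomorphisms isotopic to $f$. For such a field, $A(v)$ lies in the affine hyperplane $\{\xi=1\}$ of $H_1(M;\R)$. It is the set of rotation vectors of the invariant measures of the return map, taken with respect to the isotopy determined by $v$. We call these sets the \emph{rotation sets in the isotopy class} of $f$.

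\begin{coro}\label{rot}
Let $\dim F\geq5$ and let $K$ be a compact convex subset of the hyperplane $\{\xi=1\}$ with nonempty interior in it.
\begin{enumerate}
\item If $K$ is a rotation set in the isotopy class of $f$, then every class that is positive on $K$ is nonsingular.
\item If every nonzero class that is nonnegative on $K$ is nonsingular, then $K$ is a rotation set in the isotopy class of $f$.
\end{enumerate}
\end{coro}
\begin{proof}
Part (1) follows from Lemma \ref{schw}. For (2) choose an interior point $y$ of $K$. Let $C$ be the set of classes $\eta$ that are nonnegative on $K$ and satisfy $1\leq\eta(y)\leq2$. It is compact and convex, it lies in $N(M)$, and $\R_{>0}\cdot\Int C$ is the set of classes positive on $K$. This set contains $\xi$. Theorem \ref{main} gives $v$ with $d\pi(v)=1$ such that the same classes are positive on $A(v)$ and on $K$. Both are compact convex subsets of $\{\xi=1\}$, so they are equal.
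\end{proof}

The gap between the two conditions concerns the classes whose kernels support $K$, and our method does not close it. The blocks of Section \ref{secone} depend on the polytope, and we have no control over them as the polytope approaches the boundary of $N(M)$. In particular we do not know whether every open convex cone in $N(M)$ is contained in some $L(v)$. We also do not know whether Theorem \ref{main} holds for $n=4$ or $n=5$.

\end{document}
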